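\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{palatino}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Diff}{\mathrm{Diff}}

\title[Symplectic foliations on $5$-manifolds]
{{\large Every closed almost contact $5$-manifold admits a symplectic foliation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

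\begin{abstract}
We prove that any almost contact structure on a closed $5$-manifold is homotopic to a smooth symplectic foliation of codimension one.
It follows that a closed oriented $5$-manifold carries a Poisson structure of constant rank four if and only if its third integral Stiefel--Whitney class vanishes.
\end{abstract}

\maketitle

\section{\large Introduction}

Symplectic structures have two well-known relatives in odd dimensions, namely contact structures and regular Poisson structures of corank one.
The latter are the same thing as \textit{symplectic foliations}.
In this paper, a symplectic foliation is a pair $(\F,\omega)$ consisting of a $C^\infty$ foliation $\F$ of codimension one and a $C^\infty$ section $\omega$ of $\Lambda^2T^*\F$ which is a symplectic form on every leaf.
On an oriented manifold, both a cooriented contact structure and a symplectic foliation determine an \textit{almost contact structure}, that is, a hyperplane field equipped with a linear symplectic structure.
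The existence problem asks whether every almost contact structure on a closed manifold arises in this way up to homotopy.

For contact structures, the answer is affirmative.
This was shown in dimension five by Casals, Pancholi and Presas \cite{CPP} and by Etnyre \cite{Etnyre}, and then in all dimensions by Borman, Eliashberg and Murphy \cite{BEM}.
For foliations without further structure, the problem was solved by Thurston \cite{Thurston}.
This also settles the case of symplectic foliations in dimension three, where $\omega$ is merely a leafwise area form.

In dimension five, even single examples of symplectic foliations have been hard to find.
Mitsumatsu \cite{Mitsumatsu} constructed one on $S^5$ from the Milnor fibration of a simple elliptic singularity, and treated cusp singularities in the same way.
Mori \cite{Mori} obtained one on $S^4\times S^1$, and further constructions appear in the theses of Osorno Torres \cite{Osorno} and Toussaint \cite{Toussaint}.
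To the best of our knowledge, the existence problem for general closed $5$-manifolds has remained open.

Our purpose is to solve it: \textit{every almost contact structure on a closed $5$-manifold is homotopic to a symplectic foliation} (Theorem~\ref{main}).

The strategy shares some ingredients with recent work of Kasuya and Oba \cite{Kasuya-Oba} on symplectic fillings of singularity links.
They do not fill a link directly.
Instead, they start from a product cobordism with a spare boundary component and close that component with a cap.
To build their caps, they make a Lagrangian torus symplectic by Gompf's perturbation \cite{Gompf} and then take a sum with an elliptic surface.

We also face a filling problem.
Using an open book of the $5$-manifold and an open book of its binding, we first construct a symplectic foliation outside a neighborhood of a single circle.
It remains to fill the foliated boundary $S^1\times S^3$ without changing the manifold.
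For this, we insert nodal elliptic fibers into $[-1,1]\times T^4$ and obtain a foliated cobordism containing a $3$-sphere whose intersections with the leaves are Lagrangian.
We close the two spare boundary components with caps built from sums along tori, and perturb the form so that the sphere becomes leafwise symplectic.
The result is $S^5$, and the complement of the $3$-sphere is the filling we need.

One difference from \cite{Kasuya-Oba} lies in the perturbation.
Their Lagrangian torus is homologically essential, whereas our sphere contains a null-homologous torus leaf.
No closed $2$-form can make this torus symplectic.
We use a form which is closed only along the leaves, and we design the holonomy of the caps so that this form extends over them.

Let us mention some related results.
On open manifolds, the existence problem was solved by Fernandes and Frejlich \cite{Fernandes-Frejlich}.
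It is essential that the foliation is allowed to change, as the examples of Bertelson \cite{Bertelson} show.
On closed manifolds, Gironella and Toussaint \cite{Gironella-Toussaint} obtained existence results for the weaker notion of a conformal symplectic foliation.

Our filling is specific to dimension five, and we leave the following question open.

\begin{question}
Is every almost contact structure on a closed manifold of dimension at least seven homotopic to a symplectic foliation?
\end{question}

The rest of the paper has three sections.
Section~\ref{open books} collects elementary facts and constructs a symplectic foliation on the complement of a circle.
Section~\ref{cobordism} is devoted to the cobordism containing the leafwise Lagrangian sphere.
In Section~\ref{section: main}, we construct the caps and deduce Theorem~\ref{main}.

\section{\large Symplectic foliations and open books}\label{open books}

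All objects are smooth, and $S^1=\R/\Z$.
A foliation on a manifold with boundary is assumed to be transverse to the boundary.
We use the same symbol for a differential form and its restriction to the leaves.
On $\C$ we use the coordinates $\rho=\pi|\zeta|^2$ and $\theta=\frac{1}{2\pi}\arg\zeta$, and we put $D(\rho_1)=\{\rho\leq\rho_1\}$.

\subsection{Three elementary lemmas}

\begin{lemma}\label{pullback}
Let $\pi\colon P\to Q$ be a surface bundle over a $3$-manifold with a symplectic foliation $(\G,\sigma)$.
Let $\Omega$ be a closed $2$-form on $P$ which is nondegenerate on the fibers and satisfies $\Omega^2=0$.
Then $(\pi^{-1}\G,\ \Omega+\pi^*\sigma)$ is a symplectic foliation.
\end{lemma}

\begin{proof}
The form is leafwise closed, and its square $2\Omega\wedge\pi^*\sigma$ is a leafwise volume form.
\end{proof}

In particular, we can form the \textit{product} of $(Q,\G,\sigma)$ and a surface with an area form.

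\begin{lemma}\label{solid torus}
The solid torus $S^1\times D^2$ has a foliation which equals $\ker ds$ near the boundary, where $s$ is the angular coordinate of $D^2$.
Any leafwise area form given near the boundary extends to a leafwise area form of this foliation.
\end{lemma}

\begin{proof}
This is a part of the Reeb foliation of $S^3$.
Let $z$ be the coordinate of $S^1$ and $r$ the radius of $D^2$.
Take $\ker\big(b_1(r)ds+b_2(r)dr+b_3(r)dz\big)$, where the $b_i$ have no common zero, $b_1$ and $b_3$ have disjoint supports, and $(b_1,b_2,b_3)$ equals $(0,0,1)$ near $r=0$ and $(1,0,0)$ near $r=1$.
This plane field is integrable and orientable.
Since the boundary is connected, the area form extends by a partition of unity.
\end{proof}

A submanifold is called a \textit{Poisson transversal} if it is transverse to the leaves and meets them in symplectic submanifolds.
It inherits a symplectic foliation.
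The next lemma is a special case of the normal form theorem in \cite{Frejlich-Marcut}.

\begin{lemma}\label{nbhd}
A closed Poisson transversal $N$ of codimension two with trivial normal bundle has a neighborhood isomorphic to the product of $N$ and $(D(\varepsilon),d\rho\wedge d\theta)$ for some $\varepsilon>0$.
\end{lemma}

\begin{proof}
Choose a symplectic trivialization of the symplectic orthogonal of $TN\cap T\F$ in $T\F|_N$.
The exponential map of a leafwise metric gives a tubular neighborhood $N\times D(\varepsilon)$ whose disks lie in leaves.
Hence $\F$ is the pull-back of $\F|_N$ there.
The given leafwise form and the product form agree along $N$.
The radial contraction of the disks preserves each leaf, so their difference has a leafwise primitive vanishing along $N$.
Moser's argument now applies, with a vector field tangent to the leaves.
\end{proof}

\subsection{Open books}
We denote the mapping torus of a diffeomorphism $\psi$ of $X$ by $X_\psi$.
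The existence of contact structures \cite{CPP, BEM} and the open book theorem of Giroux and Mohsen (\cite{Giroux}, see also \cite{Presas}) together give the following.

\begin{theorem}[\cite{CPP, BEM, Giroux}]\label{GM}
Let $M$ be a closed connected oriented $5$-manifold with an almost contact structure $\xi$.
Then there are a connected $4$-dimensional Weinstein domain $(X,\lambda_X)$ and a symplectomorphism $\psi$ of $X$, equal to the identity near $B=\partial X$, such that
$$M=X_\psi\cup(B\times D^2).$$
On $X_\psi$, the structure $\xi$ is homotopic to the tangent field of the fibers equipped with $d\lambda_X$.
\end{theorem}

The binding $B$ is a contact $3$-manifold, and it is connected because $X$ is Weinstein.
By \cite{Giroux}, its contact structure is supported by an open book, and also by any positive stabilization of that open book.
Moreover, two contact structures supported by the same open book are isotopic.

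\begin{lemma}\label{binding}
The contact structure of $B$ is supported by an open book whose binding is a null-homotopic knot.
\end{lemma}

\begin{proof}
Take a supporting open book with page $\Sigma_0$, and disjoint properly embedded arcs which cut $\Sigma_0$ into a disk.
Plumb a positive Hopf band along each arc, and let $\Sigma$ be the new page.
Each Hopf band is the union of a rectangle around the arc and a new band.
Each long side of the new band, together with one long side of the rectangle, forms a boundary component of the Hopf band, which is an unknot.
Thus these two sides are homotopic in $B$ relative to their endpoints.
Replacing the sides of the bands by those of the rectangles turns $\partial\Sigma$ into the boundary of the disk.
Hence $\partial\Sigma$ is connected and null-homotopic.
\end{proof}

We now foliate the complement of a circle.
The first step of the proof is a version of the passage from a convex boundary to a fibered one due to Eliashberg \cite{Eliashberg}.

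\begin{prop}\label{reduction}
Let $M$ be as in Theorem~\ref{GM}, and let $(\G,\sigma)$ be a symplectic foliation on $S^3$ with an unknotted closed transversal.
Then there are a null-homotopic embedded circle in $M\setminus X_\psi$ and a symplectic foliation on the complement $M^\circ$ of an open tubular neighborhood of this circle, with the following properties.
\begin{enumerate}
\item On $X_\psi$, it is the foliation by the fibers, with a positive constant multiple of $d\lambda_X$.
\item Near $\partial M^\circ$, it is the product of an annulus and $(S^3,\G,L\sigma)$ for some constant $L>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(\Sigma,\varphi)$ be the open book of $B$ given by Lemma~\ref{binding}, and let $\theta\colon Y=\Sigma_\varphi\to S^1$ be the mapping torus.
Take a collar $A=(-1,0]\times S^1$ of $\partial\Sigma$, with coordinates $(\ell,x)$, on which $\varphi$ is the identity.
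As in \cite{Thurston-Winkelnkemper}, choose a $1$-form $\beta$ on $Y$ such that $d\beta$ is positive on the fibers and $\beta=e^\ell dx$ on $A\times S^1$.

First we give corners to the page $X$.
On the $4$-manifold
$$\big(Y\times(0,\infty)\big)\cup(A\times\C),$$
where $\rho$ is the coordinate of $(0,\infty)$, the form $\lambda=\beta+\rho\,d\theta$ is a Liouville form.
Let $V$ be its Liouville vector field, and let $R$ be the vector field on $Y$ with $\iota_Rd\beta=0$ and $d\theta(R)=1$.
Evaluating $\iota_Vd\lambda=\lambda$ on $R$ gives $d\rho(V)=\rho+\beta(R)$, which is positive when $\rho\geq\rho_0$ for some large $\rho_0$.
On $A\times\C$ we have $V=\partial_\ell+\rho\partial_\rho$.

Let $k$ be a function on $Y$ which equals $\rho_0$ outside $A\times S^1$, is a non-increasing function of $\ell$ on $A\times S^1$, and vanishes transversely at $\ell=-1/2$.
The closed hypersurface $H=\{\rho=k\}$ is transverse to $V$.
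The form $d\lambda$ is positive on its pages $\{\theta=\mathrm{const}\}$, and $\lambda$ is positive on its binding $\{\rho=0\}$.
Hence $(H,\ker\lambda)$ is supported by $(\Sigma,\varphi)$ and is contactomorphic to $B$.

Fix $\rho_1>\rho_0$.
After scaling $\lambda_X$ down and inserting a piece of the symplectization of $B$, we can attach the region $\{k\leq\rho\leq\rho_1\}$ to $X$ along $H$.
The flow of $V$ shows that this region is a collar of $H$.
We obtain a symplectic manifold with corners $\hat X$ whose boundary is
$$\partial\hat X=(Y\times\{\rho_1\})\cup(\partial\Sigma\times D(\rho_1)).$$
Extend $\psi$ by the identity.
Then $M=\hat X_\psi\cup(\partial\hat X\times D^2)$, and
$$M^\circ=\hat X_\psi\cup(Y\times D^2)$$
is the complement of a tubular neighborhood of the knot $\partial\Sigma\subset B\times\{0\}$.
We foliate $\hat X_\psi$ by the fibers of its projection $t\colon\hat X_\psi\to S^1$.

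Next we foliate $Y\times D^2$.
By Lemma~\ref{nbhd}, for large $L$ the unknotted transversal has a neighborhood $D(\rho_1+1)\times S^1$ on which $(\G,L\sigma)=(\ker dt,\,d\rho\wedge d\theta)$.
The maps $(\theta,t)\mapsto(\theta+nt,t)$, $n\in\Z$, preserve this model.
So we may assume that the $t$-circles give the Seifert framing.
Then
$$S^3=(D(\rho_1)\times S^1)\cup(S^1\times D^2),$$
where, on the second piece, $\theta$ is the coordinate of $S^1$ and $(\rho,t)$ are collar coordinates of $D^2$.
Apply Lemma~\ref{pullback} to the bundle $Y\times D^2\to S^1\times D^2$ with $\Omega=d\beta$.
Near $Y\times\partial D^2$ the result is $(\ker dt,\,d\beta+d\rho\wedge d\theta)$, so it continues the symplectic foliation of $\hat X_\psi$.
Near $\partial M^\circ=\partial\Sigma\times S^3$, the two pieces together form the product of $(A,d\beta)$ and $(S^3,\G,L\sigma)$.
\end{proof}

\section{\large A cobordism containing a leafwise Lagrangian sphere}\label{cobordism}

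\subsection{Linear data on the $3$-torus}
Let $(x_1,x_2,y)$ be the coordinates of $T^3=\R^3/\Z^3$, and put
$$\omega_0=(dx_1+dx_2)\wedge dy,\qquad \nu=\partial_{x_1}-\partial_{x_2}.$$
The vector $\nu$ spans the kernel of $\omega_0$.
Hence, for a constant $1$-form $\lambda$ on $T^3$, the following three conditions are equivalent: $\lambda(\nu)\neq0$; $\omega_0$ is nondegenerate on $\ker\lambda$; and $\omega_0+dr\wedge\lambda$ is symplectic on $T^3\times\R$.

Table~\ref{data} lists three vectors $e_i$ and three $1$-forms $a_i$.
It also lists integral linear coordinates $(x,y,z)$ of $T^3$ in which
$$e_i=\partial_x,\qquad a_i=dz,\qquad \omega_0=c\,(dx+m\,dz)\wedge dy.$$

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|c|c|c}
\hline
$i$ & $e_i$ & $a_i$ & $a_i(\nu)$ & $(x,z)$ & $(c,m)$\\
\hline
$1$ & $\partial_{x_1}$ & $-dx_2$ & $1$ & $(x_1+x_2,\,-x_2)$ & $(1,0)$\\
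$2$ & $\partial_{x_2}$ & $dx_1$ & $1$ & $(x_1+x_2,\,x_1)$ & $(1,0)$\\
$3$ & $-\partial_{x_1}-\partial_{x_2}$ & $dx_1-dx_2$ & $2$ & $(-x_2,\,x_1-x_2)$ & $(-2,-\frac12)$\\
\hline
\end{tabular}
\medskip
\caption{Vanishing cycles and adapted coordinates}
\label{data}
\end{table}

Let $\Phi_i$ be the automorphism of $T^3$ given by $\Phi_i(w)=w+y(w)e_i$.
These automorphisms commute, and $\Phi_1\Phi_2\Phi_3=\mathrm{id}$ because $e_1+e_2+e_3=0$.
They all preserve $\omega_0$ and $\nu$, and $\Phi_i$ preserves $a_i$.

We fix open intervals $J_1,J_2,J_3$ with disjoint closures in $(0,1)\subset S^1$, arranged in increasing order.
We also fix an open interval $I$ with $\bar J_1\cup\bar J_2\subset I$ and $\bar I\subset(0,1)\setminus\bar J_3$.
The group of compactly supported diffeomorphisms of an open interval $J$ is denoted by $\Diff_c(J)$.

\begin{definition}[standard collar]\label{standard}
Let $r$ and $s$ be the last two coordinates of $T^3\times[0,\varepsilon)\times S^1$.
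A triple $(\F,\omega,\tau)$ on this collar is called \textit{standard} if
$$\F=\ker\Big(ds-\sum_{i=1}^3f_i(s)\alpha_i\Big),\qquad \omega=\omega_0+dr\wedge\lambda_s,\qquad \tau=p(s)\,\alpha_1\wedge\alpha_2,$$
where the following conditions hold.
\begin{enumerate}
\item[(a)] Each $\alpha_i$ is a primitive integral constant $1$-form on $T^3$ with $\alpha_i(\nu)\neq0$.
\item[(b)] Each $f_i$ has compact support in $J_i$, and the time-one map of the vector field $f_i\partial_s$ is a commutator in $\Diff_c(J_i)$.
\item[(c)] $\lambda_s$ is a loop of constant $1$-forms on $T^3$ with $\lambda_s(\nu)\neq0$, and it is independent of $s$ on each $J_i$.
\item[(d)] $p$ has compact support in $I$.
\end{enumerate}
\end{definition}

For a standard triple, $(\F,\omega)$ is a symplectic foliation.
Indeed, the leaves are transverse to $\partial_s$, which spans the kernel of $\omega$, and $d\omega$ is a multiple of $ds$ which vanishes over each $J_i$.
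The form $\tau$ is leafwise closed, since $d\tau=p'\,ds\wedge\alpha_1\wedge\alpha_2$ and $ds=f_1\alpha_1+f_2\alpha_2$ on the leaves over $I$.

\subsection{A nodal elliptic fiber}
Let $\pi\colon\E\to\Delta$ be the standard elliptic fibration over a small disk $\Delta\subset\C$ with a nodal fiber over $0$; see \cite[Chapter~V]{BHPV}.
Its fiber over $q\neq0$ is $\C^*/q^{\Z}$.
Near the node there are coordinates $(u_1,u_2)$ with $\pi=u_1u_2$, where $u_1$ is the coordinate of $\C^*$.

For each branch of $\log q$, the formula $u_1=e^{2\pi\sqrt{-1}x}q^y$ defines coordinates $(x,y)\in T^2$ on the regular fibers.
Passing to the next branch replaces $(x,y)$ by $(x-y,y)$.
Using this transition map, we extend $\E$ to a smooth fibration over all of $\C$.

The maps $(x,y)\mapsto(x+t,y)$ and $(x,y)\mapsto(-x,-y)$ generate a fiberwise action of $O(2)$ on $\E$, which is holomorphic over $\Delta$.
Near the node, these maps are
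$$(u_1,u_2)\mapsto(e^{2\pi\sqrt{-1}t}u_1,\,e^{-2\pi\sqrt{-1}t}u_2),\qquad (u_1,u_2)\mapsto(u_2,u_1).$$
The circle subgroup acts freely away from the node, and we denote its generator by $\partial_x$.
Over a segment starting at $0\in\C$, the circles $\{y=1/2\}$ and the node form a smooth disk, called the \textit{thimble}.
Near the node it is given by $|u_1|=|u_2|$ and $\arg(u_1u_2)=\mathrm{const}$.

\begin{lemma}\label{Omega}
There is a closed $O(2)$-invariant $2$-form $\Omega$ on $\E$ which is positive on the fibers away from the node, satisfies $\Omega^2>0$ at the node, and equals $dx\wedge dy$ outside $\pi^{-1}(\Delta)$.
It vanishes on every thimble.
\end{lemma}

\begin{proof}
The Weierstrass model embeds $\pi^{-1}(\Delta)$ in $\C P^2\times\Delta$.
Hence there is a K\"ahler form $\Omega'$ on $\pi^{-1}(\Delta)$ whose fibers have area $1$.
The second homology of $\pi^{-1}(\Delta\setminus\{0\})$ is generated by a fiber and the torus $\{y=1/2,\ |q|=\mathrm{const}\}$.
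The latter bounds the cone $\{|u_1|=|u_2|\}$, so both $\Omega'$ and $dx\wedge dy$ have integral zero over it.
Thus $\Omega'=dx\wedge dy+d\mu$ over $\Delta\setminus\{0\}$ for some $1$-form $\mu$.

Let $\chi\colon\C\to[0,1]$ have compact support in $\Delta$ and equal $1$ near $0$.
The form $dx\wedge dy+d((\chi\circ\pi)\mu)$ extends over the nodal fiber as $\Omega'$.
On each regular fiber it is a convex combination of two positive forms.
Its average over $O(2)$ is the desired form $\Omega$.

The group $O(2)$ acts on a thimble in the standard way, so each point of the thimble is fixed by a reflection.
Hence every invariant $2$-form vanishes on it.
\end{proof}

\subsection{The cobordism}

\begin{theorem}\label{W}
There are a compact $5$-manifold $W$ bounded by two copies of $T^3\times S^1$, a symplectic foliation $(\F,\omega)$ on $W$, a leafwise closed $2$-form $\tau$, and a $3$-sphere $N$ in the interior of $W$ with the following properties.
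\begin{enumerate}
\item $N$ is transverse to $\F$, and $\F|_N$ has an unknotted closed transversal.
On the leaves of $\F|_N$, the form $\omega$ vanishes and $\tau$ is an area form.
\item The triple $(\F,\omega,\tau)$ is standard near each boundary component.
\item Filling both boundary components with $T^3\times D^2$ yields a homotopy $5$-sphere.
\end{enumerate}
\end{theorem}

\begin{proof}
\textit{The manifold.}
Let $(r,s)$ be the coordinates of the annulus $[-1,1]\times S^1$, and choose $s_i\in J_i$.
We regard the strip $[-1,1]\times J_i$ as a subset of $\C$ by $q=s-s_i+\sqrt{-1}\,r$, and take $\Delta$ so small that its closure lies in the interior of each strip.
Put
$$W_i=\pi^{-1}([-1,1]\times J_i)\times S^1,$$
with coordinate $z$ on the last factor.
Choose a branch of $\log q$ off the segment $R_i=\{s=s_i,\ r\geq0\}$.
The $i$-th row of Table~\ref{data} then identifies the part of $W_i$ lying over the complement of $R_i$ with a trivial $T^3$-bundle.
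We obtain $W$ by gluing $W_1,W_2,W_3$ in this way to
$$T^3\times\big(([-1,1]\times S^1)\setminus(R_1\cup R_2\cup R_3)\big).$$

\smallskip
\textit{The symplectic foliation.}
Take a bump function which is nonzero at $s_i$, and let $f_i$ be the difference between this function and a translate of it, with disjoint supports in $J_i$.
The time-one map of $f_i\partial_s$ is $g\,hg^{-1}h^{-1}$, where $g$ is the time-one map for the bump function and $h\in\Diff_c(J_i)$ is the translation on the support of $g$.
So condition (b) holds.
We choose the sign so that $cf_i(s_i)<0$, where $c$ is taken from the $i$-th row of Table~\ref{data}.

On $W_i$, define
$$\eta=ds-f_i(s)\,dz,\qquad \omega=c\,(\Omega+m\,dz\wedge\iota_{\partial_x}\Omega)+C\,dr\wedge dz,$$
where $C>0$ is a constant.
Then $\eta\wedge d\eta=0$.
Locally, $\Omega+m\,dz\wedge\iota_{\partial_x}\Omega$ is the pull-back of $\Omega$ by the diffeomorphism which rotates $\E\times\{z\}$ by the angle $mz$.
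This diffeomorphism preserves $r$, $s$ and $z$.
Hence $\omega$ is closed, and to check nondegeneracy we may assume that $m=0$.
In this case
$$\omega^2\wedge\eta=c\,\big(2C\,\Omega\wedge ds\wedge dr-cf_i\,\Omega^2\big)\wedge dz.$$
The first term in the parentheses is nonnegative and vanishes only at the node.
The second term $-cf_i\Omega^2$ has compact support and is positive near the node.
Therefore $\omega^2\wedge\eta$ is nowhere zero for large $C$, and $(\ker\eta,\omega)$ is a symplectic foliation on $W_i$.

Away from $\pi^{-1}(\Delta)\times S^1$ we have $\eta=ds-f_ia_i$ and $\omega=\omega_0+C\,dr\wedge a_i$.
Since every $a_i(\nu)$ is positive, there is a loop $\lambda_s$ of constant $1$-forms with $\lambda_s(\nu)>0$ and $\lambda_s=Ca_i$ for $s\in J_i$.
We extend the symplectic foliation over the rest of $W$ by $(\ker ds,\ \omega_0+dr\wedge\lambda_s)$.

\smallskip
\textit{Proof of (1).}
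Let $N$ be the closure of
$$\{r=0,\ y=1/2,\ s_1<s<s_2\}\cong T^2\times(s_1,s_2).$$
For $i=1,2$, the intersection $N\cap W_i$ is the product of a thimble and $S^1$.
Thus $N$ is a union of two solid tori with meridians $e_1$ and $e_2$.
It is a $3$-sphere, and the two core circles form a Hopf link.
Off the cores we have $\eta(\partial_s)=1$, and along the cores $\eta=-f_i(s_i)dz$.
Hence $N$ is transverse to $\F$, and the cores are closed transversals.
The functions $r$ and $y$ are constant on $N$ away from the cores, and the thimbles are invariant under the circle action.
By Lemma~\ref{Omega}, it follows that $\omega$ vanishes on $N$.

Take a small $\delta>0$ such that $f_1$ has no zero on $[s_1,s_1+\delta]$ and $f_2$ has no zero on $[s_2-\delta,s_2]$.
Let $p\geq0$ be a function which is positive exactly on $(s_1+\delta,s_2-\delta)$, and put
$$\tau_0=p(s)\,a_1\wedge a_2.$$
This form is smooth on $W$, and it is leafwise closed by the computation following Definition~\ref{standard}.

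Off the cores, the leaves of $\F|_N$ are locally graphs over $T^2$, so $a_1\wedge a_2$ orients them.
This orientation extends over the cores, since $N$ is simply connected and the complement of the cores is connected.
The form $\tau_0$ is positive on these leaves, except on the two solid tori
$$U_1=N\cap\{s\leq s_1+\delta\},\qquad U_2=N\cap\{s\geq s_2-\delta\},$$
where it vanishes.
On $U_i$ the leaves are transverse to the $S^1$-factor.
Hence the pull-back of a suitably oriented area form of the thimble is positive on them.
This pull-back is exact.
So there is a $1$-form $\mu$ on $W$, vanishing near $\partial W$, such that $d\mu$ is positive on the leaves of $\F|_N$ near $U_1\cup U_2$.
By compactness, $\tau=\tau_0+\delta'd\mu$ is positive on all the leaves of $\F|_N$ for small $\delta'>0$.

\smallskip
\textit{Proof of (2).}
Near $r=-1$ the triple is standard with $\alpha_i=a_i$.
The component $\{r=1\}$ is a $T^3$-bundle over $S^1$ whose transition maps at $s_1,s_2,s_3$ are $\Phi_1,\Phi_2,\Phi_3$, or all three of their inverses.
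Their product is the identity.
Hence this bundle has a trivialization which differs from the old one by a product of the $\Phi_i^{\pm1}$ on each of the three arcs between the points $s_i$.

This change preserves $\omega_0$, $\nu$ and the integral lattice.
Since $\Phi_i$ preserves $a_i$, the form $a_i$ becomes a single constant form $\alpha_i$ over the whole of $J_i$.
Likewise, $a_1\wedge a_2$ becomes $\alpha_1\wedge\alpha_2$ over $(s_1,s_2)$.
Passing to the inward coordinate $1-r$ only changes the sign of $\lambda_s$.
Thus the triple is standard near $r=1$.

We still have some freedom in this trivialization.
Let $\chi\colon[0,1]\to[0,1]$ rise from $0$ to $1$ within an interval on which $p$ and all the $f_i$ vanish.
For $n\in\Z$, the change $y\mapsto y+n\chi(s)$ preserves the foliation and both leafwise forms.

\smallskip
\textit{Proof of (3).}
Let $Z_0$ be the closed manifold obtained by filling.
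It maps onto $S^2$ with generic fiber $T^3$.
The torus $T^2$ of translations in $(x_1,x_2)$ acts on $Z_0$.
The action is free away from the three circles $\{\mathrm{node}\}\times S^1\subset W_i$, and the stabilizer of the $i$-th circle is generated by $e_i$.

Near a node, the map $(u_1u_2,\,|u_1|^2-|u_2|^2)$ identifies the orbit space with an open subset of $\C\times\R$.
Hence $Q=Z_0/T^2$ is a circle bundle over $S^2$.
The change of trivialization above alters its Euler number by $\pm n$.
We choose $n$ so that $Q\cong S^3$.

Let $Z_0'$ be the complement of the three circles.
It is a principal $T^2$-bundle over $Q'=S^3\setminus\{3\text{ points}\}$.
Over a small sphere around the $i$-th point, it is the product of the Hopf bundle and a circle.
So the connecting homomorphism $\pi_2(Q')\to\pi_1(T^2)$ sends this sphere to $\pm e_i$.
The first two spheres form a basis of $\pi_2(Q')$, and hence this homomorphism is an isomorphism.
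The homotopy exact sequence gives $\pi_1(Z_0')=\pi_2(Z_0')=0$.
By general position $Z_0$ is also $2$-connected, and by Poincar\'e duality it is a homotopy sphere.
\end{proof}

\section{\large Main Theorem}\label{section: main}

We first show that a standard collar can be capped off, in such a way that the form $\tau$ extends and the cap has the fundamental group and homology of $T^3\times D^2$.
The main theorem will follow by applying this to the two boundary components of $W$.

\begin{theorem}\label{caps}
Any standard triple extends over a compact $5$-manifold $K$ with $\partial K=T^3\times S^1$, as a symplectic foliation together with a leafwise closed $2$-form.
Moreover, there is a map $K\to T^3\times D^2$ which is the identity on the boundary and induces isomorphisms on the fundamental group and on integral homology.
\end{theorem}

\begin{proof}
We attach four blocks in succession.
The first three remove $f_1$, $f_2$ and $f_3$, and the fourth removes $p$.

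\smallskip
\textit{The shape of a block.}
Let $S$ be the surface obtained from the annulus $S^1\times[0,1]$, with coordinates $(z,r)$, by replacing a small disk $D_0$ with a one-holed torus $S_0$.
Take a map $j\colon S\to S^1\times[0,1]$ which is the identity near $\partial S$, is constant near $S_0$, and has nonnegative Jacobian.

Fix $i$, and choose integral linear coordinates $(x,y,z)$ on $T^3$ with $dz=\alpha_i$.
They need not be those of Table~\ref{data}.
By (a), $\omega_0$ restricts to $c\,dx\wedge dy$ with $c\neq0$ on the torus $T^2=\{z=0\}$.
Put $\hat\jmath=\mathrm{id}\times j\colon T^2\times S\to T^3\times[0,1]$.
On $T^2\times S\times[0,1]$, whose last coordinate is $s$, we define
$$\omega=\hat\jmath^{\,*}(\omega_0+dr\wedge\lambda_s)+\sigma,$$
where $\sigma$ is a $2$-form on $S$ vanishing near $\partial S$.
By (c), we have $(\omega_0+dr\wedge\lambda_s)^2=2v(s)\,dx\wedge dy\wedge dr\wedge dz$ for a nowhere zero function $v$.
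Hence
$$\omega^2=2\,dx\wedge dy\wedge\big(v(s)\,j^*(dr\wedge dz)+c\sigma\big).$$
Choose $\sigma$ so that $c\sigma$ is nonnegative with respect to the orientation $v\,dr\wedge dz$, and positive at all critical points of $j$.
Then $\omega$ is nondegenerate on every hyperplane transverse to $\partial_s$.
Furthermore,
$$d\omega=ds\wedge\hat\jmath^{\,*}(dr\wedge\partial_s\lambda_s)$$
vanishes over $S_0$ and over $J_1\cup J_2\cup J_3$.
We conclude the following.
\begin{itemize}
\item[$(*)$] If a foliation is transverse to $\partial_s$, and equals $\ker ds$ except over $S_0$ and over $J_1\cup J_2\cup J_3$, then $\omega$ is symplectic on its leaves.
\end{itemize}

Let $h_0$ be the monodromy of the trefoil knot, regarded as a diffeomorphism of $S$ supported in the interior of $S_0$.
By Moser's theorem we may assume that it preserves $\sigma$.
Our \textit{block} is the mapping torus $T^2\times S_{h_0}$, to which $\omega$ descends.
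In what follows, the foliation will be $\ker ds$ and $\tau$ will be zero near $s=0$ and $s=1$, so they descend as well.
The block has two boundary components $\{r=0\}$ and $\{r=1\}$, both equal to $T^3\times S^1$.

\smallskip
\textit{Removing $f_i$.}
Over the complement of $J_i$, we put
$$\F=\ker\Big(ds-\sum_{k\neq i}f_k(s)\,\hat\jmath^{\,*}\alpha_k\Big),\qquad \tau=p(s)\,\hat\jmath^{\,*}(\alpha_1\wedge\alpha_2).$$
As before, $\tau$ is leafwise closed.
Over $J_i$ we use the product of $T^2$ with the foliation $\G$ of $S\times J_i$ given by Lemma~\ref{holonomy} below.

If $i=3$, then $p$ vanishes near $\bar J_3$, and we extend $\tau$ by zero.
If $i=1$ or $2$, then $\alpha_1\wedge\alpha_2=b\wedge dz$ for a constant $1$-form $b$ on $T^2$.
In this case we extend $\tau$ over $J_i$ by $b\wedge\gamma$, where $\gamma$ is the leafwise closed $1$-form given by the same lemma.
By $(*)$, we obtain a symplectic foliation on the block.
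The triple is the given one near $r=0$.
Near $r=1$ it is again standard, with $f_i$ replaced by $0$ and with a new function $p$.

\smallskip
\textit{Removing $p$.}
After three blocks the foliation on the boundary collar is $\ker ds$.
For the fourth block we take $dz=\alpha_1$, so that $\tau=p(s)\,b\wedge dz$ near $r=0$.
Let $\G$ and $\gamma$ be given by Lemma~\ref{period} below.
We use the product of $T^2$ with $\G$, and put $\tau=b\wedge\gamma$.
Again $(*)$ applies.
Near $r=1$ the triple is now $(\ker ds,\ \omega_0+dr\wedge\lambda_s,\ 0)$.

\smallskip
\textit{Closing up.}
On a further collar, we replace $\lambda_s$ by forms $\lambda_{r,s}$ which pass through convex combinations from $\lambda_s$ to $\pm dz$.
The sign is chosen so that $\lambda_{r,s}(\nu)$ never vanishes.
The form $\omega_0+dr\wedge\lambda_{r,s}$ is symplectic on each leaf $\{s=\mathrm{const}\}$.
Finally, we attach $T^3\times D^2$, regarded as a $T^2$-bundle over $S^1\times D^2$ by means of $z$.
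The symplectic foliation extends over it by Lemma~\ref{solid torus} and Lemma~\ref{pullback} with $\Omega=\omega_0$.
We extend $\tau$ by zero.
This defines $K$.

\smallskip
\textit{The topology of $K$.}
The manifold $K$ is obtained from $T^3\times D^2$ by replacing four disjoint copies of $T^2\times D_0\times S^1$ with copies of $T^2\times E$, where $E$ is the trefoil exterior.
Here $\partial D_0$ is the longitude of the knot, and the $s$-circle is its meridian.
There is a homology equivalence $E\to D_0\times S^1$ which is the identity on the boundary.
It induces a map $K\to T^3\times D^2$, which is a homology equivalence by the Mayer--Vietoris sequence.

Each of the four meridians can be moved, outside the four pieces, to an $s$-circle on the last copy of $T^3\times D^2$, where it bounds a disk.
A knot group is normally generated by a meridian.
Hence the four copies of $\pi_1(E)$ have trivial image in $\pi_1(K)$.
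By van Kampen's theorem, our map is an isomorphism on fundamental groups.
\end{proof}

\begin{remark}
Writing holonomy as a commutator in order to extend a foliation is a classical device; see \cite{Thurston, Sergeraert}.
The passage from $T^2\times D_0\times S^1$ to $T^2\times E$ is the product of a circle with the knot surgery of Fintushel and Stern \cite{Fintushel-Stern}.
Here it supplies a handle on which to place holonomy, without creating any homology.
\end{remark}

We now prove the two lemmas used above, keeping the notation $S$, $S_0$, $j$ and $(z,r)$.

\begin{lemma}\label{holonomy}
Let $J$ be an open interval, and let $f$ and $p$ be functions on $J$.
Suppose that $f$ has compact support and that the time-one map of $f\partial_s$ is a commutator in $\Diff_c(J)$.
Then there are a foliation $\G$ of $S\times J$ transverse to $\partial_s$ and a leafwise closed $1$-form $\gamma$ such that
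$$(\G,\gamma)=
\begin{cases}
(\ker(ds-f\,dz),\ p\,dz) & \text{near } r=0,\\
(\ker ds,\ \tilde p\,dz) & \text{near } r=1,\\
(\ker ds,\ p\,j^*dz) & \text{near the ends of } J,
\end{cases}$$
for some function $\tilde p$ on $J$.
\end{lemma}

\begin{proof}
The group $\pi_1(S)$ is free on the two generators of the handle and the loop $\{r=1\}$.
The loop $\{r=0\}$ is the product of the commutator of the first two generators with the third.
Hence there is a flat $J$-bundle over $S$, with structure group $\Diff_c(J)$, which has the required holonomy along both boundary circles.
Since $\Diff_c(J)$ is convex, the required trivializations near $\partial S$ extend over $S$.
This gives $\G$.

The form $p\,dz$ is leafwise closed near $r=0$, because $ds\wedge dz$ vanishes on the leaves there.
The surface $S$ is a regular neighborhood of the union of a collar of $\{r=0\}$ and two bands.
Over each band the flat bundle is trivial.
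Near the two feet of the band, the form is the leafwise differential of a function.
We extend this function, and hence the form, over the band.
Now deform $S$ into a neighborhood of the collar and the bands, keeping a neighborhood of $\{r=0\}$ fixed, and lift the deformation along the leaves.
Pulling back by its final map, we get a leafwise closed $1$-form on all of $S\times J$.

Near $r=1$, this form is the sum of a form $\tilde p(s)\,dz$ and the leafwise differential of a function.
We remove the latter term by subtracting the leafwise differential of a cut-off of that function.
Near the ends of $J$, where $\G=\ker ds$, we interpolate between the resulting form and $p\,j^*dz$ by a cut-off function of $s$.
This changes only $\tilde p$ in the boundary conditions.
\end{proof}

\begin{lemma}\label{period}
Let $p$ be a function with compact support in $I$.
Then there is a foliation $\G$ of $S\times[0,1]$ which is transverse to $\partial_s$ and equals $\ker ds$ outside $S_0\times I$, together with a leafwise closed $1$-form $\gamma$ which equals $p\,dz$ near $r=0$ and vanishes near $r=1$, $s=0$ and $s=1$.
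\end{lemma}

\begin{proof}
For small $\varepsilon>0$, the map $g(s)=s+\varepsilon p(s)$ belongs to $\Diff_c(I)$.
Let $u$ be a function with compact support in $(0,1)$ such that $u(s)=s/\varepsilon$ on $I$.
Then
$$u\circ g-u=p.$$

Cut $S$ along a non-separating circle $\Gamma$ in the interior of $S_0$, with coordinate $\vartheta\in S^1$.
We obtain a four-holed sphere $P$ with two new boundary circles $\Gamma_+$ and $\Gamma_-$.
If these are labeled suitably, then there are closed $1$-forms $\gamma_\pm$ on $P$ with the following germs along the boundary:
$$
\begin{array}{c|cccc}
 & r=0 & r=1 & \Gamma_+ & \Gamma_-\\
\hline
\gamma_+ & dz & 0 & d\vartheta & 0\\
\gamma_- & -dz & 0 & 0 & d\vartheta
\end{array}
$$
Indeed, the only condition is that the integral over $\partial P$ vanishes.

On $P\times[0,1]$, foliated by $\ker ds$, put
$$\gamma=(u\circ g)\,\gamma_++u\,\gamma_-.$$
Glue $\Gamma_+\times[0,1]$ to $\Gamma_-\times[0,1]$ by $(\vartheta,s)\mapsto(\vartheta,g(s))$.
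Both the foliation and $\gamma$ descend, and $\gamma=(u\circ g-u)\,dz=p\,dz$ near $r=0$.
The linear isotopy from $g$ to the identity, applied over a neighborhood of $\Gamma$, identifies the resulting interval bundle with $S\times[0,1]$.
\end{proof}

Combining Theorems~\ref{W} and~\ref{caps}, we obtain the piece that is missing from Proposition~\ref{reduction}.

\begin{theorem}\label{sphere}
There is a symplectic foliation on $S^5$ with a Poisson transversal $N\cong S^3$ whose induced foliation has an unknotted closed transversal.
\end{theorem}

\begin{proof}
Attach the caps of Theorem~\ref{caps} to the two boundary components of $W$.
We obtain a closed manifold $Z$ with a symplectic foliation $(\F,\omega)$ and a leafwise closed $2$-form $\tau$.
By van Kampen's theorem and the Mayer--Vietoris sequence, $Z$ has the same fundamental group and homology as the homotopy sphere of Theorem~\ref{W}(3).
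Every homotopy $5$-sphere is diffeomorphic to $S^5$ \cite{Smale}, so $Z\cong S^5$.

Since $Z$ is compact, $\omega+\varepsilon\tau$ is leafwise symplectic for small $\varepsilon>0$.
Its restriction to the leaves of $\F|_N$ is the area form $\varepsilon\tau$.
\end{proof}

\begin{remark}
The last step is a leafwise form of Gompf's perturbation \cite[Lemma~1.6]{Gompf}, which in its original form requires the Lagrangian surface to be homologically nontrivial.
Our sphere $N$ contains torus leaves, for instance those lying between $J_1$ and $J_2$, and they bound in $S^5$.
So $\tau$ cannot come from a closed form on $S^5$.
Lemma~\ref{period} is what allows its periods to be cut off, by writing them as a coboundary for the holonomy.
\end{remark}

We are ready to prove the main result.

\begin{theorem}\label{main}
Every almost contact structure on a closed oriented $5$-manifold is homotopic to a smooth symplectic foliation of codimension one.
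\end{theorem}

\begin{proof}
We may assume that the manifold $M$ is connected.
Let $\xi$ be the almost contact structure, and write $M=X_\psi\cup(B\times D^2)$ as in Theorem~\ref{GM}.
Let $N\subset S^5$ be as in Theorem~\ref{sphere}.
Applying Proposition~\ref{reduction} to the symplectic foliation of $N$, we obtain $M^\circ$ and a constant $L$.
We multiply the leafwise symplectic form of $S^5$ by $L$.

The normal bundle of $N$ is trivial.
Let $Z^\circ\subset S^5$ be the complement of a small open tubular neighborhood of $N$ given by Lemma~\ref{nbhd}.
Near their boundaries, both $M^\circ$ and $Z^\circ$ are the product of $N$ and an annulus with an area form.
We join the two annuli along their boundary circles so that the area forms match.
This produces a symplectic foliation on the closed manifold
$$M'=M^\circ\cup Z^\circ.$$

We claim that $M'$ is diffeomorphic to $M$ by a map which is the identity on $X_\psi$.
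The circle removed from $M$ is null-homotopic in the $5$-manifold $M\setminus X_\psi$.
Hence it is an unknotted circle in a ball there, and $M'=M\#Z'$, where $Z'$ is the union of $D^2\times S^3$ and $Z^\circ$ along some diffeomorphism of $S^1\times S^3$.
The manifold $Z^\circ$ has the homology of a circle, and its fundamental group is normally generated by the meridian of $N$.
This meridian generates $\pi_1(S^1\times S^3)$ and is killed in $D^2\times S^3$.
It follows that $Z'$ is a homotopy sphere, and thus $Z'\cong S^5$ by \cite{Smale}.
This proves the claim.

We now have a symplectic foliation on $M$ whose almost contact structure $\xi'$ is homotopic to $\xi$ over $X_\psi$.
Up to homotopy, almost contact structures are sections of a bundle with fiber $SO(5)/U(2)\cong\C P^3$.
The only nonzero homotopy group of $\C P^3$ in degrees at most five is $\pi_2\cong\Z$.
So there is a single obstruction to a homotopy between $\xi$ and $\xi'$, and it lies in the kernel of
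$$H^2(M;\Z)\to H^2(X_\psi;\Z).$$
Since $B$ is connected, this kernel is generated by the Poincar\'e dual of $[B]$.
But $B$ bounds a page, so the kernel is zero.
Hence $\xi$ and $\xi'$ are homotopic.
\end{proof}

An oriented $5$-manifold has an almost contact structure if and only if its third integral Stiefel--Whitney class $W_3$ vanishes \cite{Gray}.
Together with \cite{CPP}, Theorem~\ref{main} therefore gives the following.

\begin{cor}
For a closed oriented $5$-manifold $M$, the following are equivalent:
\begin{enumerate}
\item $M$ admits a Poisson structure of constant rank four;
\item $M$ admits a cooriented contact structure;
\item $W_3(M)=0$.
\end{enumerate}
\end{cor}

The class $W_3$ vanishes for spin manifolds and for closed oriented $4$-manifolds.

\begin{cor}
Every closed spin $5$-manifold admits a symplectic foliation, and so does the product of a circle with any closed oriented $4$-manifold.
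\end{cor}

\end{document}
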